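\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\fu}{{\mathbf u}}
\newcommand{\fg}{{\mathbf g}}
\newcommand{\fj}{{\mathbf j}}
\newcommand{\fR}{{\mathbf R}}
\newcommand{\fQ}{{\mathbf Q}}
\newcommand{\fN}{{\mathbf N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\jx}{\langle x\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Validity of the steady triple-deck theory]{On the validity and universality of the steady triple-deck theory for incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

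\begin{document}

\begin{abstract}
We derive the steady triple-deck equations, including the nonlocal pressure--displacement law, from the incompressible Navier--Stokes equations. The flow is a Blasius boundary layer passing over a hump of length ${\rm Re}^{-3/8}$ and height ${\rm Re}^{-5/8}$, with the no-slip condition and no external force. (1) Each nondegenerate attached triple-deck solution, of any amplitude, describes exact Navier--Stokes flows in all three decks. (2) If the rescaled hump is smaller than an absolute constant, then \emph{every} family of Navier--Stokes flows that obeys Prandtl's approximation, with a small relative error in the gradient, develops the triple-deck structure, whatever the inflow and outflow. (3) Over a flat wall, Couette flow is the only attached triple-deck solution; no smallness is assumed. The proofs use the height of the streamlines as the unknown, together with maximal regularity estimates that are uniform in the Reynolds number.
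\end{abstract}
\maketitle

\section{Introduction}

\subsection{The triple-deck limit}

Let $F\in C_c^\infty(\R)$ and $\ep={\rm Re}^{-1/8}$. We consider the steady Navier--Stokes equations for $\fu=(u,v)$:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\fu\cdot\nabla\fu+\nabla p=\ep^8\Delta\fu,\quad \nabla\cdot\fu=0
&&\text{in }\Omega_{\ep,L}=\{|X|<L,\ Y>\ep^5F(X/\ep^3)\},\\
&\fu=0&&\text{on }Y=\ep^5F(X/\ep^3).
\end{aligned}\right.
\end{equation}
Let $f_B$ be the Blasius function: $2f_B'''+f_Bf_B''=0$, $f_B(0)=f_B'(0)=0$, $f_B'(\infty)=1$. Set
\[
u_B(X,\tilde y)=f_B'\big(\tilde y/\sqrt{X+X_0}\big),\qquad U_B=u_B(0,\cdot).
\]
We choose the unit of length so that $X_0=f_B''(0)^2$, that is, $U_B'(0)=1$. Prandtl's approximation of the flow is
\[
\fu_B^\ep=\big(u_B(X,\ep^{-4}Y-\ep F(X/\ep^3)),\,0\big).
\]

Near the hump this approximation misses the wall shear and the pressure gradient at leading order. The triple-deck theory of Stewartson \cite{St} and Messiter \cite{Me}, applied to humps by Smith \cite{Sm}, replaces it by the system
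\begin{equation}\label{TD}
\left\{\begin{aligned}
&u_*\p_xu_*+v_*\p_yu_*+P'=\p_y^2u_*,\quad \p_xu_*+\p_yv_*=0,\qquad y>F(x),\\
&(u_*,v_*)|_{y=F}=0,\qquad \lim_{y\to\infty}(u_*-y)=A(x),\qquad\lim_{|x|\to\infty}(u_*-y)=0,\\
&P=|\p_x|A.
\end{aligned}\right.
\end{equation}
With $X=\ep^3x$, the theory predicts the following. In the viscous sublayer $Y=\ep^5y$,
\begin{equation}\label{I}
(\ep^{-1}u,\ \ep^4\p_Yu,\ \ep^{-3}v,\ \ep^{-2}p)\to(u_*,\ \p_yu_*,\ v_*,\ P).
\end{equation}
In the main layer $Y=\ep^4\tilde y$,
\begin{equation}\label{II}
(\ep^{-1}(u-U_B),\ \ep^{-2}v,\ \ep^{-2}p)\to(AU_B',\ -A'U_B,\ P).
\end{equation}
In the upper layer $Y=\ep^3\bar y$,
\begin{equation}\label{III}
\ep^{-2}(u-1,\ v,\ p)\to e^{-\bar y|\p_x|}(-P,\ -A',\ P).
\end{equation}
These limits will be understood uniformly on compact subsets of $\{y\ge F(x)\}$, $\{\tilde y>0\}$ and $\{\bar y>0\}$ respectively, after a constant has been added to $p$.

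The rigorous literature on \eqref{TD} takes the model as given. Planti\'e \cite{Pl} studied a sublayer problem of this type in von Mises variables. Iyer and Maekawa \cite{IM} proved that Couette flow is locally rigid when $F=0$, and singled out global rigidity as an open problem. Dong, Wang, Wu and Zhang \cite{DWWZ}, whose paper is our starting point, solved the problem on a strip of large height $M$ when $F$ is bounded by a negative power of $M$. Their appendix derives \eqref{TD}--\eqref{III} formally. For the unsteady model see \cite{IV,DG}.

For flat walls, steady Prandtl expansions were justified by G\'erard-Varet and Maekawa \cite{GM}, Guo and Iyer \cite{GI}, Gao and Zhang \cite{GZ}, and Iyer and Masmoudi \cite{IMa}. These results do not reach the present regime. For example, the perturbations in \cite{GM} are $O(\ep^4)$, while the hump changes the velocity by an amount of order $\ep$ and the wall shear by a factor of order one. To our knowledge, no link between \eqref{NS} and \eqref{TD} had been proved.

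\subsection{Main results}

For a continuous function $f(x,z)$ on $\R\times[0,\infty)$ and a weight $\varpi$ on $[1,\infty)$, put
\[
\|f\|_{0,\varpi}=\sup\frac{|f|}{\varpi(\jx)},\qquad
[f]_{\gamma,\varpi}=\sup_{z,\ |x-x'|\le\jx/2}\frac{\jx^\gamma|f(x,z)-f(x',z)|}{\varpi(\jx)\,|x-x'|^\gamma},
\]
and $\|f\|_{\gamma,\varpi}=\|f\|_{0,\varpi}+[f]_{\gamma,\varpi}$. When $\varpi(r)=r^{-\beta}$ we write $\|f\|_{\gamma,\beta}$. Let $\cX$ be the set of $h$ such that
\begin{equation}\label{X}
\|(h,zh_z)\|_{\gamma+\frac13,\beta-\frac13}+\|(z^2h_x,h_z,zh_{zz})\|_{\gamma,\beta}<\infty
\quad\text{for some }\gamma\in(\tfrac13,\tfrac23),\ \beta\in(\tfrac56,1).
\end{equation}
Integrating $h_x$ up to $x=z^3$ gives $|h|\lesssim(\jx+z^3)^{1/3-\beta}$. By interpolation, $zh_z\to0$ uniformly as $z\to\infty$.

Suppose $u_*>0$ off the wall, and label the streamlines by $z=\sqrt{2\psi_*}$, where $\psi_*=\int_F^yu_*$. They are graphs $y=z+\eta_*(x,z)$ with $\eta_*(x,0)=F$. If $h_*=\p_z\eta_*$ and $J=1+h_*$, then $u_*=z/J$ and $v_*=u_*\p_x\eta_*$, and \eqref{TD} becomes
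\begin{equation}\label{TDh}
z^2J^{-3}\p_xh_*+J^{-1}\p_z\big(J^{-1}\p_z(z/J)\big)=\p_x|\p_x|A,\qquad A=-F-\int_0^\infty h_*\,dz.
\end{equation}
We call a solution \emph{attached} if $h_*\in\cX$ and $\inf J>0$. We call it \emph{nondegenerate} if the linearization of \eqref{TDh} at $h_*$, with $F$ fixed, has no nonzero solution in $\cX$.

Our first result has no smallness assumption.

\begin{thm}\label{thm1}
Let $(u_*,v_*,P,A)$ be a nondegenerate attached solution of \eqref{TD}. There are $L,C>0$ such that, for all small $\ep$, the system \eqref{NS} has a smooth solution that satisfies
\[
\|\fu-\fu_B^\ep\|_{L^\infty(\Omega_{\ep,L})}\le C\ep,\qquad \lim_{Y\to\infty}\fu=(1,0),
\]
and for which \eqref{I}, \eqref{II} and \eqref{III} hold as $\ep\to0$.
\end{thm}

Our second and principal result goes in the opposite direction: the Navier--Stokes equations force the triple-deck structure. Put $|F|_*=\sup\jx^2(|F''|+|F'''|)$. Consider any family of smooth solutions of \eqref{NS} in $\Omega_{\ep,L}\cap\{Y<L\}$, for some fixed $L\in(0,X_0)$, such that on this set
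\begin{equation}\label{H}
\|\fu-\fu_B^\ep\|_{L^\infty}+\|p\|_{L^\infty}\to0,\qquad \ep^4\|\nabla(\fu-\fu_B^\ep)\|_{L^\infty}\le\delta_1.
\end{equation}

\begin{thm}\label{thm2}
There are absolute constants $\delta_0,\delta_1>0$ such that the following holds if $|F|_*\le\delta_0$.

{\rm(a)} The system \eqref{TD} has a nondegenerate attached solution with $h_*=O(|F|_*)$. The flows constructed from it in Theorem \ref{thm1} satisfy \eqref{H}.

{\rm(b)} Every family satisfying \eqref{H} obeys \eqref{I}, and the limits for $v$ and $p$ in \eqref{II} and \eqref{III}, with this triple-deck solution.
\end{thm}

The last result concerns \eqref{TD} alone.

\begin{thm}\label{thm3}
Every attached solution satisfies
\begin{equation}\label{drag}
\int_\R PF'\,dx=\int_\R\int_0^\infty z\,\mathsf s\,\mathsf s_z^2\,dz\,dx+\frac13\int_\R(1-\sqrt\tau)^2(1+2\sqrt\tau)\,dx,
\end{equation}
where $\mathsf s=u_*/z$ and $\tau=\p_yu_*|_{y=F}$. In particular, if $F=0$, then Couette flow is the only attached solution.
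\end{thm}

\begin{rem}
Since $\ep^4\nabla\fu_B^\ep$ is of order one, \eqref{H} only asks for a fixed small relative error in the gradient. It involves no rate of convergence, no condition at $X=\pm L$ or $Y=L$, and no assumption on the length scales of the disturbance. It allows $o(1)$ changes of the oncoming profile, which is why $u$ is omitted from \eqref{II} and \eqref{III} in part {\rm(b)}.
\end{rem}

\begin{rem}
In Theorem \ref{thm1} the length $L$ is small but independent of $\ep$, and the traces at $X=\pm L$ come from the construction. We do not prove that attached solutions exist for large $F$, and we give no rates in \eqref{I}--\eqref{III}. Reversed flow is not treated. Thus Theorem \ref{thm3} answers the global question of \cite{IM} only in the attached class.
\end{rem}

\subsection{Main difficulties and key ideas}

In the sublayer the nonlinear terms are as large as the linear ones. We avoid a higher-order expansion, which would be of no use for Theorem \ref{thm2}(b). The linear estimates must therefore lose neither a derivative nor a power of $\ep$.

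The first idea is to write the full Navier--Stokes system for the displacement $\eta$ of the streamlines. The transformation goes back to von Mises and Dubreil-Jacotin, and $\eta$ is a nonlinear version of the quotients used in \cite{GI,GZ}. The hump becomes a Dirichlet datum, and each nonlinear term carries the same weights as a linear one.

The principal part is exactly an Airy operator composed with a Rayleigh operator. The corresponding approximate factorization of the Orr--Sommerfeld operator appears in \cite{GM}. We invert the product in the supremum norm, uniformly in all parameters. The law $P=|\p_x|A$ then arises as a limit at fixed frequency.

The last point is that \eqref{H} gives no modulus of continuity for the coefficients. Lemma \ref{tame} uses the vorticity equation to bound the nonlinear terms \emph{linearly} in the highest norm. This yields a regularity estimate that is uniform in the Reynolds number.

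\subsection{Notations and organization of the paper}

We fix an even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. The space $\cB$ consists of the continuous functions on $[0,\infty)$ that vanish at infinity, with the supremum norm. The space $\cY_{\gamma,\beta}$ consists of the real vector fields $f=(f_1,f_2)$ with $\|f\|_{\gamma,\beta}<\infty$ and $f(x,\cdot)\in\cB^2$. Constants never depend on $\ep$. We often use the following inequality, valid for $\gamma<\gamma'$, $\beta<\beta'$ and any $\theta>0$:
\begin{equation}\label{interp}
\|f\|_{\gamma,\beta}\le\theta\|f\|_{\gamma',\beta'}+C_\theta\|f\|_{L^\infty}.
\end{equation}

Section 2 contains the reformulation and the nonlinear estimate, and Section 3 the linear theory. The three theorems are proved in Sections 4--6. The appendix treats the Blasius flow.

\section{Streamline formulation and nonlinear estimates}

From now on
\[
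\mu=\ep^2,\qquad U(z)=\ep^{-1}U_B(\ep z),\qquad \p_1=\mu\p_x,\qquad\nabla=(\p_1,\p_z),\qquad\Delta=\nabla\cdot\nabla.
\]
For $\ep=0$ we put $U=z$ and $\p_1=0$. Measure lengths in units of $\ep^5$ and velocities in units of $\ep$, and write $p=\ep^2\mathsf p$. Then \eqref{NS} is the Navier--Stokes system with viscosity $\mu$ in the variables $(x_1,y)=(x/\mu,y)$.

Let the streamline $\{\psi=\int_0^zU\}$ be the graph $y=z+\eta(x,z)$. Write $\fg=(k,h)=\nabla\eta$ and $J=1+h>0$. The velocity is $UJ^{-1}(1,k)$, so the no-slip condition reduces to $\eta(x,0)=F$. Define
\[
a=\begin{pmatrix}J&-k\\-k&\frac{1+k^2}{J}\end{pmatrix},\qquad
b=\Big(\frac kJ,\ \frac12-\frac{1+k^2}{2J^2}\Big),\qquad
\cD b=\frac{\nabla\cdot(U^2b)}{U}=U\nabla\cdot b+2U'b_2.
\]

\begin{lem}
The vorticity is $\omega=U'-\cD b$, and the momentum equations are equivalent to
\begin{equation}\label{R}
(-\mu^{-1}\p_z\mathsf p,\ \p_x\mathsf p)=\fR(\fg):=U^2\p_xb+a\nabla\omega.
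\end{equation}
A pressure exists if and only if $\nabla\cdot\fR(\fg)=0$, that is, $U\p_x\omega=\nabla\cdot(a\nabla\omega)$.
\end{lem}

\begin{proof}
The Euclidean Laplacian is $J^{-1}\nabla\cdot(a\nabla)$. Hence
\[
U\omega=\frac UJ\Big[\p_z\Big(U\frac{1+k^2}J\Big)-U\p_1k\Big]=\p_z\Big(U^2\frac{1+k^2}{2J^2}\Big)-\p_1\Big(\frac{U^2k}J\Big),
\]
where we used $\p_1J=\p_zk$. This is the first claim. In Bernoulli's form the momentum equations read
\[
d\big(\mathsf p+\tfrac12U^2-U^2b_2\big)=U\omega\,dz+\mu\big((a\nabla\omega)_2\,dx_1-(a\nabla\omega)_1\,dz\big).
\]
Inserting the formula for $\omega$ gives \eqref{R}.
\end{proof}

We collect the relevant derivatives in two lists:
\[
\Sigma\fg=(\fg,\ U\nabla\fg),\qquad
\Theta\fg=(U^2\p_x\fg,\ \nabla\fg,\ U'\nabla\fg,\ U\nabla^2\fg,\ U''\fg).
\]
Since $b=\fg+O(|\fg|^2)$, the chain rule gives
\begin{equation}\label{struct}
\begin{aligned}
&\fR(\fg)=\cC(\Sigma\fg)\Theta\fg+U''ae_2=\fR^0\fg+\fQ(\fg)+U''ae_2,\\
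&\fR^0\fg=\cC(0)\Theta\fg=U^2\p_x\fg-\nabla\cD\fg.
\end{aligned}
\end{equation}
The matrix $\cC$ is smooth for $J>0$ and independent of $\ep$. Each term of $\fQ$ has one of the forms
\begin{equation}\label{forms}
m(\fg)\,(\Theta\fg)_i\ \text{ with }m(0)=0,\qquad\text{or}\qquad m(\fg)\,U\,\nabla\fg\,\nabla\fg .
\end{equation}
We also record an identity. If $h$ is bounded and $w=Uh'+2U'h$, then on any interval $[0,z_0]$ where $U'>0$,
\begin{equation}\label{wall}
h'=\frac{2U'}{U^3}\int_0^zU^2\Big(\frac w{2U'}\Big)'.
\end{equation}
It follows by integrating by parts in $U^2h=\int_0^zUw$.

A weight $\varpi$ is \emph{admissible} if $r^{\beta_1}\varpi$ is nonincreasing and $r^{\beta_2}\varpi$ is nondecreasing, for some $0<\beta_1\le\beta_2<1$. Let $\sigma(\xi)$, $\xi\ne0$, be a smooth family of operators between spaces of bounded continuous functions of $z$. It has \emph{order} $-s$ if $\|\p_\xi^j\sigma\|\le C_j|\xi|^{-s-j}$ for all $j$. We decompose $\sigma=\sum_\rho\sigma_\rho$ smoothly, where $\rho\in2^{\mathbb Z}$ and $\sigma_\rho$ is supported in $|\xi|\sim1/\rho$.

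\begin{lem}\label{mult}
Let $\sigma$ have order $-s$, let $\varpi$ be admissible, and let $0\le\gamma<1$. With $r=\jx$,
\begin{equation}\label{dyadic}
|\sigma_\rho(D)f|+\rho|\p_x\sigma_\rho(D)f|\le C\rho^s\|f\|_{\gamma,\varpi}
\begin{cases}(\rho/r)^\gamma\varpi(r),&\rho\le r,\\ \varpi(\rho),&\rho\ge r.\end{cases}
\end{equation}
If $\gamma+s>0$, then $|\sigma(D)f|\le C\|f\|_{\gamma,\varpi}\sum_{\rho\ge r}\rho^s\varpi(\rho)$. If in addition this sum converges and $\gamma+s<1$, then $[\sigma(D)f]_{\gamma+s,r^s\varpi}\le C\|f\|_{\gamma,\varpi}$.
\end{lem}

\begin{proof}
The kernels of $\sigma_\rho(D)$ and $\rho\p_x\sigma_\rho(D)$ have mean zero and norm at most $C\rho^{s-1}\langle x/\rho\rangle^{-3}$. Also $\int_{|x|<R}\varpi(\jx)\,dx\le CR\varpi(R)$ for $R\ge1$. This gives the case $\rho\ge r$. For $\rho\le r$, subtract $f(x)$ under the integral. The region $|x-x'|\le r/2$ gives the stated bound, and its complement gives $C\rho^s(\rho/r)^2\varpi(r)\|f\|_{0,\varpi}$. The other claims follow by summation. For the H\"older bound, use the derivative estimate when $\rho\ge|x-x'|$.
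\end{proof}

In the next lemma $[\cdot]_\gamma$ is the usual H\"older seminorm in $x\in I$, at fixed $z$.

\begin{lem}\label{tame}
Let $\eta$ be a smooth solution of $\nabla\cdot\fR(\fg)=0$ on $I\times[0,z_*]$, where $|I|=r\le\ep^{-3}$ and $z_*\ge2/\ep$. Assume that $|\Sigma\fg|\le\delta$, with $\delta$ below an absolute constant. Let $M\ge r^{-5/6}$ satisfy
\[
r^{-1/2}|\Theta\fg|+[\Theta\fg]_{1/2}+[\Sigma\fg]_{5/6}\le M\quad\text{for all }z.
\]
Then
\begin{equation}\label{tame1}
|\Theta\fg|\le C\big(M^{2/5}+\ep^{-2/3}M^{2/3}\big),\qquad[\fQ(\fg)]_{1/2}\le C\delta^{2/5}M.
\end{equation}
\end{lem}

\begin{proof}
Fix $z$ and put
\[
\rho=\min\Big\{r,\ \max\big(M^{-6/5},(\mu/M)^{2/3},(U(z)^2/M)^{2/3}\big)\Big\},\qquad B=M\rho^{1/2}.
\]
We have $|\fg|\le\delta$, $[\fg]_{5/6}\le M$ and $[\p_x\fg]_{1/2}\le M/\max(\mu,U^2)$. By interpolation, $[\fg]_{1/2}\le C\delta^{2/5}\rho^{-1/2}$. By \eqref{forms},
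\[
[\fQ(\fg)]_{1/2}\le C\delta M+C[\fg]_{1/2}\sup_I|\Theta\fg(\cdot,z)|.
\]
So both claims follow once we show $|\Theta\fg(\cdot,z)|\le CB$. If $\rho=r$, this is an assumption.

Let $\rho<r$. Then $\ep$, $\rho^{-1/3}$, $\mu/\rho$ and $U(z)^2/\rho$ are at most $B$. Put $I'=[0,2/B]$ if $z\le2/B$, and $I'=[z-1/B,z]$ otherwise. On $I'$ we have $U^2/\rho\le CB$ and $U/\rho\le CB^2$. Take any subinterval $I_0\subset I$ of length $\rho$, and let a bar denote a smooth average over $I_0$. On $I_0\times I'$ we have $|\Theta\fg-\overline{\Theta\fg}|\le B$.

Since $\p_zk=\p_1h$, every component of $\Theta\fg$ other than $h_z$, $U'h_z$, $Uh_{zz}$ is a component of $U^2\p_x\fg$, $\mu\p_x\Sigma\fg$ or $U''\fg$. Integrating by parts in the average shows that these components are $O(B)$. Let $T=\sup_{I_0\times I'}(|h_z|+U|h_{zz}|)$ and $w=Uh_z+2U'h$. Then
\[
a\nabla\omega=-w_ze_2+O(B+\delta T).
\]
Averaging the vorticity equation gives
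\[
\big|\p_z\overline{(a\nabla\omega)_2}\big|\le CU/\rho+C(\mu/\rho)(B+\delta T)\le CB(B+\delta T).
\]
Thus $\overline w_z$ is constant on $I'$ up to $O(B+\delta T)$. Since $|w|\le C$ and $|I'|\ge1/B$, we get $|\overline w_z|\le C(B+\delta T)$.

The same bound holds for $\overline h_z$. This follows from \eqref{wall} if $z\le2/B$, and from $|h_z|\le\delta/U$ otherwise. It then holds for $U\overline h_{zz}$ as well. Hence $T\le CB+C\delta T$, and so $T\le CB$.
\end{proof}

\section{The solvability of the linear system}

\subsection{Estimates at a fixed frequency}

Here $\p_x=i\xi$ and $\p_1=i\alpha$, with independent parameters $\xi,\alpha>0$. We put
\[
|\eta|_\xi=\xi^{1/3}\|\Sigma\nabla\eta\|_\infty+\|\Theta\nabla\eta\|_\infty.
\]
We allow any profile $U\in C^2[0,\infty)$ such that
\begin{equation}\label{U}
M_0^{-1}\le\frac{U}{\min(z,\Lambda)}\le M_0,\qquad|U'|\le M_0,\qquad|U''|\le M_0\kappa,\qquad\kappa\Lambda\ge1.
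\end{equation}
With $w=\cD\nabla\eta$, the equation $\nabla\cdot(\fR^0\nabla\eta-f)=0$ reads
\begin{equation}\label{OS}
(i\xi U-\Delta)w=\nabla\cdot f,\qquad\nabla\cdot(U^2\nabla\eta)=Uw.
\end{equation}

\begin{prop}\label{ode}
There are $K\ge1$ and $C,c>0$, depending only on $M_0$, with the following property. If $\xi\ge K\kappa^3$, $\alpha>0$ and $f\in\cB^2$, then \eqref{OS} has exactly one solution with $\eta(0)=0$ and $|\eta|_\xi<\infty$. It satisfies
\[
|\eta|_\xi\le C\|f\|_\infty,
\]
and the components of $\Sigma\nabla\eta$ and $\Theta\nabla\eta$ lie in $\cB$. If $f$ is supported in $[0,R]$, then any solution, whatever the value of $\eta(0)$, satisfies
\begin{equation}\label{decay}
\xi^{1/3}|w(z)|\le Ce^{-c\xi^{1/3}(z-R)}\big(\|f\|_\infty+|\eta|_\xi\big).
\end{equation}
\end{prop}

\begin{proof}
Rescaling $z$ and $U$ by $\xi^{-1/3}$ and $\eta$ by $\xi^{-2/3}$, we may assume $\xi=1$ and $\kappa\le K^{-1/3}$. By density we may assume that $f$ has compact support. Normalize $\|f\|_\infty=1$. Put $\lambda=(1+U+\alpha^2)^{1/2}$ and $d=1/\lambda(0)$.

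\smallskip
\textbf{Step 1.} The Airy equation.

By the Poincar\'e inequality on $(0,1)$, every $w\in H_0^1$ satisfies
\[
{\rm Re}\,(1-i)\int\big(|w'|^2+(\alpha^2+iU)|w|^2\big)\ge c\int\big(|w'|^2+\lambda^2|w|^2\big).
\]
So the first equation in \eqref{OS} has a solution $w_f\in H^1_0$. Fix $z_0$, let $s=|\int_{z_0}^z\lambda|$, and test with $e^{-2cs}\bar w_f$ for small $c$. Since $|d\lambda/ds|\le M_0$, we have $\lambda(z_0)\le(1+M_0s)\lambda$. Hence
\begin{equation}\label{agmon}
\int e^{-2cs}\big(|w_f'|^2+\lambda^2|w_f|^2\big)\le C\int e^{-2cs}|f|^2\le\frac C{\lambda(z_0)}.
\end{equation}
On $[z_0,z_0+1/\lambda(z_0)]$ we have $\lambda\sim\lambda(z_0)$, and the Sobolev inequality gives $\lambda|w_f|\le C$. The equation then gives $|(w_f'+f_2)'|\le C\lambda$. With \eqref{agmon} this yields $|w_f'|\le C$. Beyond the support of $f$, the same argument gives exponential decay.

There is a homogeneous solution $W$ with
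\[
W(0)=d,\qquad\lambda|W|+|W'|\le Ce^{-cz/d}.
\]
Indeed, $(iU-\Delta)(d\chi(z/d))$ is the derivative of an $O(1)$ function supported in $[0,2d]$, so the above construction corrects $d\chi(z/d)$. The estimate \eqref{agmon} also applies to bounded solutions that vanish at $0$. Thus all bounded solutions have the form $w=w_f+c_0W$. Since $|w(0)|\le Cd|\eta|_1$, this proves \eqref{decay}.

\smallskip
\textbf{Step 2.} The Rayleigh equation.

Let $\phi$ be the increasing solution of $(U^2\phi')'=\alpha^2U^2\phi$ with $\phi(0)=1$. It is given by the Volterra equation $\phi'=\alpha^2U^{-2}\int_0^zU^2\phi$. Put $q=\phi\int_z^\infty(U\phi)^{-2}$, so that $U^2(\phi'q-\phi q')=1$.

On an interval of length $1/(2\alpha)$ one has $\int(v'^2+\alpha^2v^2)\ge c\alpha\sup v^2$. Applied to $U^2\phi\phi'=\int_0^zU^2(\phi'^2+\alpha^2\phi^2)$, this gives $\phi'\ge c\alpha\phi$ for $z\ge1/\alpha$. Hence $q$ decays exponentially. Applied to $-U^2qq'=\int_z^\infty U^2(q'^2+\alpha^2q^2)$, it gives $-q'\ge c\alpha q$ everywhere. Therefore
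\begin{equation}\label{green}
\alpha\int_0^z\phi\le C\phi,\qquad\alpha\int_z^\infty q\le Cq,\qquad U^2(\phi'q+\phi|q'|+\alpha\phi q)\le C.
\end{equation}
Since $\phi\le C$ on $[0,2d]$, we also have $q(d)\ge c/d$. As $-U^2q'\le1$, it follows that
\begin{equation}\label{qU}
qU\le Cq(d)(z+d).
\end{equation}

The only bounded solution of the second equation in \eqref{OS} is
\[
\eta=-qI_1-\phi I_2,\qquad\eta'=-q'I_1-\phi'I_2,\qquad I_1=\int_0^z\phi Uw,\quad I_2=\int_z^\infty qUw.
\]
Let $w=w_f+c_0W$ with $|c_0|\le C$. Then $Uw=\nabla\cdot G$, where $G=-i(f+\nabla w)$ is $O(1)$. Integration by parts and \eqref{green} give $|I_1|\le C\phi$ and $|I_2|\le Cq$. So
\begin{equation}\label{ray1}
U^2|\nabla\eta|\le C.
\end{equation}
If $\alpha\ge1$ and $z\ge d$, we use instead $|w|\le Cd$ and $U(t)\le CU(z)t/z$ for $t\ge z$. This gives $|I_1|\le Cd^2U\phi$ and $|I_2|\le Cd^2Uq$. Combining the two cases with \eqref{qU}, we get for all $\alpha$
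\begin{equation}\label{ray2}
U|\nabla\eta|\le Cd^2\quad(z\ge d),\qquad\Big|\int_0^\infty qUw_f\Big|\le Cd^3q(d).
\end{equation}

\smallskip
\textbf{Step 3.} The boundary condition.

We claim that, for $K$ large,
\begin{equation}\label{disp}
\Big|\int_0^\infty qUW\Big|\ge cd^3q(d).
\end{equation}
Since $\eta(0)=-\int qUw$, the condition $\eta(0)=0$ then determines $c_0$, and $|c_0|\le C$. This proves existence and uniqueness.

Suppose that \eqref{disp} fails along a sequence with $\kappa\to0$ and $c\to0$. In the variable $t=z/d$, consider $W/d$ and $qU/(dq(d))$. Note that $(qU)''=(\alpha^2+U''/U)qU$. Along a subsequence the two functions converge to $W_0$ and $\Gamma$, where
\[
W_0''=(a_0^2+i\tau_0t)W_0,\qquad W_0(0)=1,\qquad|W_0|\le Ce^{-ct},
\]
\[
\Gamma''=a_0^2\Gamma,\qquad0\le\Gamma\le C(1+t),\qquad\Gamma(1)>0,\qquad\int_0^\infty\Gamma W_0=0.
\]
Here $a_0=\lim\alpha d$ and $\tau_0=\lim d^3U'(0)$ are not both zero.

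If $a_0=0$, then $\Gamma=c_1+c_2t$ with $c_1,c_2\ge0$. Also $W_0=Ai(\vartheta t)/Ai(0)$ with $\vartheta=\tau_0^{1/3}e^{i\pi/6}$. The numbers
\begin{equation}\label{airy}
\int_0^\infty Ai(\vartheta t)\,dt=\frac1{3\vartheta},\qquad\int_0^\infty t\,Ai(\vartheta t)\,dt=\frac{|Ai'(0)|}{\vartheta^2}
\end{equation}
both have positive real part, a contradiction.

If $a_0>0$, then $\Gamma$ is a multiple of $e^{-a_0t}$. The orthogonality shows that
\[
\zeta(t)=\frac1{a_0t}\int_0^t\sinh\big(a_0(t-t')\big)W_0(t')\,dt'
\]
decays exponentially. With $\Delta_0=\p_t^2-a_0^2$ we have $\zeta(0)=0$ and $W_0=t\Delta_0\zeta+2\zeta'$. The integral $\int tW_0\bar\zeta=-\int t^2(|\zeta'|^2+a_0^2|\zeta|^2)$ is real. Therefore
\[
0={\rm Re}\int\Delta_0W_0\,\bar\zeta=\int t|\Delta_0\zeta|^2+|\zeta'(0)|^2.
\]
This contradicts $2\zeta'(0)=W_0(0)=1$.

\smallskip
\textbf{Step 4.} The remaining derivatives.

We have
\begin{equation}\label{eta2}
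U\eta''+2U'\eta'=w+\alpha^2U\eta.
\end{equation}
On $[0,d]$ this gives $|\eta'|\le Cd+C\alpha^2\int_0^z|\eta|$, and so $|\nabla\eta|\le Cd$ by Gronwall's lemma. With \eqref{ray2} we get $(d+U)|\nabla\eta|\le Cd^2$ everywhere.

Now \eqref{eta2} gives $U|\eta''|\le Cd$. Its right side has an $O(1)$ derivative, so \eqref{wall} gives $|\eta''|\le C$ on $[0,d]$. Thus $(d+U)|\nabla^2\eta|\le Cd$. Differentiating \eqref{eta2} gives $U|\nabla^3\eta|\le C$. Together with \eqref{ray1}, this proves $|\eta|_1\le C$. Since $f$ has compact support, $w$ and $w'$ decay exponentially, and so do $\eta$ and its first three derivatives.
\end{proof}

We return to $U=\ep^{-1}U_B(\ep z)$ and $\alpha=\ep^2\xi$. Then \eqref{U} holds with $\kappa=\ep$ and $\Lambda=1/\ep$, and we fix the corresponding $K$. For $\xi\ge K\ep^3$ we have $|e^{-\alpha z}|_\xi\le C\xi^2$. So we may prescribe $\eta(0)=\hat F\in\mathbb C$, and then
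\begin{equation}\label{odeF}
|\eta|_\xi\le C\big(\|f\|_\infty+\xi^2|\hat F|\big).
\end{equation}
Negative frequencies are obtained by conjugation. The next lemma produces the pressure--displacement law.

\begin{lem}\label{limit}
Fix $\xi>0$, $f$ and $\hat F$, and let $\ep\to0$. Then $\Sigma\nabla\eta$ and $\Theta\nabla\eta$ converge locally uniformly to the corresponding lists for $(0,h)$ at $\ep=0$. Here $h$ is the unique solution, with these lists bounded, of
\begin{equation}\label{lin0}
i\xi z^2h-zh''-3h'=f_2+i\xi\hat P,\qquad\hat P=\xi\hat A,\qquad\hat A=-\hat F-\int_0^\infty h.
\end{equation}
Moreover $\eta(z)+\hat Ae^{-\alpha z}\to0$ when $\ep\to0$ and $z\to\infty$ with $\alpha z$ bounded.
\end{lem}

\begin{proof}
The flux $\fj=i\xi U^2\nabla\eta-\nabla w-f$ is bounded, and $j_2'=-i\alpha j_1$. Along a subsequence, $\eta'\to h$ locally uniformly, and $j_2$ tends locally uniformly to a constant, which we call $i\xi\hat P$. Hence $w'$ converges. By \eqref{wall} and \eqref{eta2}, so do $\eta''$ and $U\eta'''$. This gives the first equation in \eqref{lin0}.

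Consider $\mathsf P=j_2/(i\xi)$ and $\mathsf N=\xi\eta$ as functions of $t=\alpha z$. They satisfy
\[
\frac{d\mathsf P}{dt}=(\ep U)^2\mathsf N+\frac{i\alpha w+f_1}\xi,\qquad
(\ep U)^2\frac{d\mathsf N}{dt}=\mathsf P+\frac1{i\xi}\Big(\alpha\frac{dw}{dt}+f_2\Big).
\]
Every term is bounded by \eqref{odeF}, and so is $w$. For $t>0$ we have $\ep U\to1$ and $f\to0$. The limits are therefore bounded solutions of $\mathsf P'=\mathsf N$, $\mathsf N'=\mathsf P$ with $\mathsf P(0)=\hat P$. Thus $\mathsf N\to-\hat Pe^{-t}$. On the other hand,
\[
|\eta(z)-\eta(R)|\le C_\xi\int_R^zU^{-2}\le C_\xi(R^{-1}+\alpha z).
\]
Letting $\ep\to0$, and then $t\to0$ and $R\to\infty$, we obtain $\hat P=\xi\hat A$ and the last claim.

It remains to prove uniqueness, which also removes the subsequence. For zero data, $w=zh'+2h$ is a bounded solution of $w''=i\xi zw$, so it is a multiple of $Ai((i\xi)^{1/3}z)$. Moreover $\hat P=\lim z^2h=\int zw$ and $\int h=\int w$. Hence $\int(z+\xi)w=0$, and $w=0$ by \eqref{airy}. So $h=0$.
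\end{proof}

\subsection{The solution operator}

Regard the solution in \eqref{odeF} as a function of the data $(f,\xi^2\hat F)$. The equation at frequency $\xi'$ is the equation at $\xi$, with $f$ changed by a polynomial in $\xi'/\xi-1$. This polynomial has no constant term, and its coefficients are linear in $f$ and $\Theta\nabla\eta$. By a Neumann series, the solution is analytic in $\xi'/\xi$ on a fixed disc about $1$.

We thus obtain symbols of the following orders, uniformly in $\ep$:
\begin{equation}\label{orders}
\begin{array}{c|c|c|c|c}
\Theta\fg&\Sigma\fg&U^{1/2}\Sigma\fg&U\fg,\ \ (1+\ep z)^{-1}\int_0^zh&U^2\fg\\ \hline
0&-\frac13&-\frac12&-\frac23&-1
\end{array}
\end{equation}
The third entry follows by interpolation between $U^2\fg$ and $U\nabla^2\fg$. For the fourth we used $|\xi|\ge\ep^3$ and
\begin{equation}\label{inth}
\int_0^z|h|\le C\int_0^z\frac{|\eta|_\xi}{|\xi|^{1/3}+|\xi|U^2}\le C\big(|\xi|^{-2/3}+\ep^2z|\xi|^{-1}\big)|\eta|_\xi.
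\end{equation}
These bounds pass to the limit problem \eqref{lin0}.

To dispose of the frequencies $|\xi|<K\ep^3$, we modify the data far from the hump. Put $\Pi=\chi(D/K\ep^3)$ and $\chi_0=\chi(\ep^3x/L_0)$. The kernel of $\Pi$ has width $1/(K\ep^3)$, so
\begin{equation}\label{low}
\|\chi_0\Pi f\|_{\gamma,\beta}\le C(KL_0)^\beta\|f\|_{0,\beta}\qquad(0<\gamma,\beta<1).
\end{equation}
Fix $L_0$ so that this constant is at most $\frac12$ for the finitely many exponents used below. Set $\tilde f=(1-\chi_0\Pi)^{-1}f$ and $\tilde F=(1-\chi_0\Pi)^{-1}F$. Then $(1-\Pi)\tilde f=f$ and $(1-\Pi)\tilde F=F$ for $|X|\le L_0$. As $\ep\to0$, we have $\|\tilde f-f\|_\infty\le C\ep^{3\beta}\|f\|_{0,\beta}$ and $\|\tilde F''-F''\|_{\gamma,\beta}\to0$.

Let $\eta=S_\ep(f,F)$ be obtained by applying the above multipliers to $(1-\Pi)(\tilde f,\tilde F)$. Then
\begin{equation}\label{solves}
\nabla\cdot(\fR^0\nabla\eta-f)=0,\qquad\eta|_{z=0}=F\qquad\text{for }|X|<L_0.
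\end{equation}
Let $S_0(f,F)=F+\int_0^zh$ be defined by the multiplier of \eqref{lin0}, without any cutoff.

\begin{prop}\label{S}
Let $0<\gamma<\frac23$, $\frac13<\beta<1$ and $f\in\cY_{\gamma,\beta}$. Let $\eta=S_\ep(f,F)$ and $\fg=\nabla\eta$, with $\ep\ge0$ small.

{\rm(i)} We have
\[
\|\Theta\fg\|_{\gamma,\beta}+\|\Sigma\fg\|_{\gamma+\frac13,\beta-\frac13}\le C(\|f\|_{\gamma,\beta}+|F|_*).
\]
If $\beta>\frac23$, the suprema of $U^{1/2}|\Sigma\fg|$, $U|\fg|$ and $(1+\ep z)^{-1}|\int_0^zh|$ obey the same bound.

{\rm(ii)} Let $\gamma>\frac13$ and $\beta>\frac23$. Let $f_\ep$ be bounded in $\cY_{\gamma,\beta}$ and converge uniformly to $f$. Let $A$ and $P$ belong to $S_0(f,F)$. Then $A\in C^1$ and $|A'|\le C\jx^{-\beta-1/3}$. For $\eta=S_\ep(f_\ep,F)$ the following limits hold locally uniformly:
\begin{itemize}
\item in $(x,z)$, the functions $\Sigma\fg$, $\Theta\fg$, $\eta$, $\p_x\eta$ converge to those of $S_0(f,F)$;
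\item in $(x,\ep z)\in\R\times(0,\infty)$, $\ (\eta,\p_x\eta,Uh)\to(-A,-A',0)$;
\item in $(x,\bar z)\in\R\times(0,\infty)$ with $\bar z=\ep^2z$, $\ (\p_x\eta,|\p_x|\eta)\to-e^{-\bar z|\p_x|}(A',P)$.
\end{itemize}

{\rm(iii)} If $h\in\cX$ solves $z^2h_x-zh_{zz}-3h_z=f_2+\p_x|\p_x|A$ with $A=-F-\int_0^\infty h$, and $\beta>\frac23$, then $h=\p_zS_0(f,F)$.
\end{prop}

\begin{proof}
Part (i) and the claim on $A'$ follow from \eqref{orders} and Lemma \ref{mult}.

In (ii), the dyadic series of all the listed quantities converge uniformly in $\ep$, by \eqref{dyadic}, \eqref{orders} and \eqref{inth}. Each term converges by Lemma \ref{limit} and dominated convergence, first in the kernel and then in the convolution.

For (iii), apply the uniqueness argument of Lemma \ref{limit} to the difference of the two solutions. On $\xi\ne0$ its $w$ has Fourier transform $c(\xi)Ai((i\xi)^{1/3}z)$, where $c$ is a distribution, and \eqref{airy} gives $c=0$. The difference is thus a polynomial in $x$. It decays, so it vanishes.
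\end{proof}

\subsection{Linearization at a large solution}

Let $h_*$ be an attached solution. Let $\Sigma_*$ and $\Theta_*$ be the lists of $(0,h_*)$ at $\ep=0$. Let $(\gamma',\beta')$ be exponents for $h_*$ in \eqref{X}. Fix $\gamma\in(\frac13,\gamma')$ and $\beta\in(\frac56,\beta')$, and write $\cY=\cY_{\gamma,\beta}$. Define
\[
\cK_\ep f=\mathsf c\,\Theta\fg+\big(\cC'(\Sigma_*)\Sigma\fg\big)\Theta_*,\qquad\mathsf c=\cC(\Sigma_*)-\cC(0),\qquad\fg=\nabla S_\ep(f,0).
\]

\begin{prop}\label{inv}
If $h_*$ is nondegenerate, then $1+\cK_\ep$ is invertible on $\cY$ for small $\ep>0$, and its inverse is uniformly bounded.
\end{prop}

\begin{proof}
Let $\cK_{\ep,t}$ be the operator built from $th_*$, $0\le t\le1$. Steps 1--3 do not use the equation for $h_*$. They hold uniformly in $t$, which we omit from the notation. Write $Tf=\Theta\nabla S_\ep(f,0)=\sigma(D)\tilde f$.

\smallskip
\textbf{Step 1.} Frozen coefficients.

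Fix $x_0$, and put $J=1+h_*(x_0,\cdot)$, $y=\int_0^zJ$ and $\tilde U=U/J$. By \eqref{X}, $\tilde U$ satisfies \eqref{U} as a function of $y$, with $\kappa=1$ and $\Lambda=1/\ep$. Let $\tilde\fR^0$ be the model flux for $\tilde U$ in the variable $y$. At a fixed frequency, the chain rule gives
\[
(J\tilde R^0_1,\tilde R^0_2)=U^2b_*\p_x\fg-a_*\nabla\cD(b_*\fg),\qquad a_*={\rm diag}(J,J^{-1}),\quad b_*={\rm diag}(J^{-1},J^{-3}).
\]
The divergence of this field is $J$ times the divergence of $\tilde\fR^0$ in the new variables. The field differs from $\cC(\Sigma_*(x_0))\Theta\fg$ by $O(|\Sigma\fg|)$. For $|\xi|\ge1$, the norms $|\eta|_\xi$ in the two sets of variables are equivalent.

Let $\eta$ solve \eqref{OS} with $\eta(0)=0$, and put $f'=(1+\mathsf c(x_0)\sigma(\xi))f$. Then $\cC(\Sigma_*(x_0))\Theta\fg-f'$ is divergence free. Proposition \ref{ode} for $\tilde U$ gives, for large $|\xi|$,
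\[
|\eta|_\xi\le C\|f'\|_\infty+C|\xi|^{-1/3}|\eta|_\xi.
\]
Hence $\|f\|_\infty\le C\|f'\|_\infty$ for $|\xi|\ge K_1$, with $C$ and $K_1$ independent of $x_0$. By continuity in $t$, the operator $1+\mathsf c(x_0)\sigma(\xi)$ is invertible there. Its inverse is a symbol of order $0$.

\smallskip
\textbf{Step 2.} We show that
\begin{equation}\label{garding}
\|f\|_\cY\le C\|(1+\cK_\ep)f\|_\cY+C\|f\|_\infty.
\end{equation}

By Proposition \ref{S}(i), the second term of $\cK_\ep f$ has norm at most $C\|f\|_{\gamma-\frac13,\frac12}$. By \eqref{interp} we may drop it.

Let $\varphi\in C_c^\infty(\R)$. The functions $(T-\sigma(D))\varphi f$, $\varphi(T-\sigma(D))f$ and $[\sigma(D),\varphi]f$ have $\cY$-norm at most $C_\varphi\|f\|_{0,\frac12}$. For the first two this follows from \eqref{low}. In the commutator, each piece with $\rho\le1$ gains a factor $\rho$. The pieces with $\rho>1$ add up to a kernel that is $O(\jx^{-1})$ and has derivative $O(\jx^{-2})$.

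Applying the inverse symbol of Step 1 to the high frequencies of $\varphi f$, we obtain
\begin{equation}\label{frozen}
\|\varphi f\|_\cY\le C_0\|(1+\mathsf c(x_0)T)\varphi f\|_\cY+C_\varphi\|f\|_{0,\frac12},
\end{equation}
with $C_0$ independent of $\varphi$ and $x_0$.

Recall that $\|\mathsf c\|_{\gamma+\frac13,\beta-\frac13}<\infty$. So there are a finite partition of unity $\{\varphi_j\}$, cutoffs $\tilde\varphi_j$ equal to $1$ on ${\rm supp}\,\varphi_j$, and points $x_j$, such that $\|\tilde\varphi_j(\mathsf c-\mathsf c(x_j))\|_{\gamma,0}$ is as small as we wish. One piece is a neighbourhood of infinity. For it we put $\mathsf c(x_j)=0$, and \eqref{frozen} is trivial. In \eqref{frozen} replace $\mathsf c(x_j)$ by $\mathsf c$, absorb the error, and commute $\varphi_j$ with $T$. Summing over $j$ and using \eqref{interp} gives \eqref{garding}.

\smallskip
\textbf{Step 3.} Compactness.

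Let $\ep_n\to0$, $\|f_n\|_\cY\le1$ and $(1+\cK_{\ep_n})f_n\to0$. We claim that $f_n$ is precompact in $L^\infty$.

Put $\fg_n=\nabla S_{\ep_n}(f_n,0)$ and $\fj_n=\fR^0\fg_n-f_n$. The lists $\Sigma\fg_n$ are equicontinuous, and small at infinity by Proposition \ref{S}(i). So they are precompact in $L^\infty$.

The following sequences are bounded and uniformly H\"older in $x$:
\[
U^2\p_x\fg_n,\qquad\mu\p_x\Sigma\fg_n,\qquad U''\fg_n,\qquad j_{n,2}.
\]
After mollification in $x$, their $z$-derivatives are locally bounded. For the last one we use $\p_zj_{n,2}=-\mu\p_xj_{n,1}$. Hence they are locally precompact. The same holds for $\p_zh_n$ in $\{z>0\}$.

Now $\mathsf c$ vanishes at infinity, and $z\p_zh_*$ vanishes both at infinity and at $z=0$. Up to precompact sequences we therefore have
\[
\cK_{\ep_n}f_n=-(J^{-4}-1)(U\p_z^2h_n+3U'\p_zh_n)e_2=(J^{-4}-1)f_{n,2}\,e_2,\qquad J=1+h_*.
\]
Thus $(f_{n,1},J^{-4}f_{n,2})$ is precompact, which proves the claim.

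\smallskip
\textbf{Step 4.} Conclusion.

Suppose that $\|f_n\|_\cY=1$ in Step 3, with $t=1$. By Proposition \ref{S}(ii), a limit point $f$ satisfies $(1+\cK_0)f=0$. Then $\p_zS_0(f,0)\in\cX$ solves the linearized equation, so it vanishes, and hence $f=0$. This contradicts \eqref{garding}. So $1+\cK_\ep$ is uniformly bounded below.

Let $\{(x_i,z_i)\}$ be a dense sequence. By Steps 2 and 3 and the same argument by contradiction, there is an $m$ such that
\[
\|f\|_\cY\le m\|(1+\cK_{\ep,t})f\|_\cY+m\sum_{i\le m}|f(x_i,z_i)|\qquad(0<\ep<1/m,\ 0\le t\le1).
\]
So $1+\cK_{\ep,t}$ is semi-Fredholm. The index is constant along a norm-continuous path of semi-Fredholm operators \cite[IV.5]{Ka}, and it is zero at $t=0$. Hence $1+\cK_\ep$ is onto.
\end{proof}

\section{Existence of Navier--Stokes solutions}

\begin{proof}[Proof of Theorem \ref{thm1}]
We keep the notation of Section 3.3. Put $f_*=-\mathsf c\,\Theta_*\in\cY_{\gamma',\beta'}$. By Proposition \ref{S}(iii), $\eta_*=S_0(f_*,F)$.

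\smallskip
\textbf{Step 1.} Construction of the solution.

Let $L\le L_0$. The appendix provides the Blasius displacement $\eta^B$, cut off to $|X|\le4L$. Its gradient $\fg^B$ and its lists $\Sigma^B,\Theta^B$ satisfy
\begin{equation}\label{blas}
\begin{aligned}
&|\Sigma^B|+\jx|\p_x\Sigma^B|\le C\ep^3\jx,\qquad|\Theta^B|+\jx|\p_x\Theta^B|\le C\ep,\\
&\|\mathbf r_\ep\|_{\gamma',\beta'}\le C_L\ep^2,\qquad\text{where }\mathbf r_\ep=\chi(X/L)\fR(\fg^B).
\end{aligned}
\end{equation}
For $f\in\cY$ near $f_*$, let $\fg=\nabla S_\ep(f,F)$ and define $G_\ep(f)=f+\fN_\ep+\mathbf r_\ep$, where
\[
\begin{aligned}
\fN_\ep={}&\big[\cC(\Sigma^B+\Sigma\fg)-\cC(0)\big]\Theta\fg+\big[\cC(\Sigma^B+\Sigma\fg)-\cC(\Sigma^B)\big]\Theta^B\\
&+\chi(X/L)\,U''\big[a(\fg^B+\fg)-a(\fg^B)\big]e_2.
\end{aligned}
\]
If $G_\ep(f)=0$, then $\fR(\fg^B+\fg)=\fR^0\fg-f$ for $|X|<L$. This field is divergence free by \eqref{solves}.

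At $f=f_*$, Proposition \ref{S} shows that $\Sigma\fg\to\Sigma_*$ uniformly and $\Theta\fg\to\Theta_*$ locally uniformly. Hence, for small $L$ and $\ep$, we have $1+h^B+h\ge c>0$ on a fixed ball about $f_*$. On this ball $G_\ep$ has uniformly bounded second derivatives. Also $G_\ep(f_*)$ is bounded in $\cY_{\gamma',\beta'}$ and tends to zero uniformly. By \eqref{interp}, $G_\ep(f_*)\to0$ in $\cY$.

We claim that
\begin{equation}\label{DG}
\|DG_\ep(f_*)-1-\cK_\ep\|_{\cY\to\cY}\le CL^{1/3}+o(1).
\end{equation}
By \eqref{blas}, $\|\Sigma^B\|_{\gamma,0}\le CL$ and $\|(\Theta^B,\chi(X/L)U'')\|_{\gamma,\frac13}\le CL^{1/3}$. Moreover $\|\Sigma\fg-\Sigma_*\|_{\gamma,0}\to0$. It remains to treat the products $(\Theta\fg-\Theta_*)\Sigma\dot\fg$, where $\dot\fg=\nabla S_\ep(\dot f,0)$ and $\|\dot f\|_\cY\le1$. They are bounded in $\cY_{\gamma',\beta'}$. They tend to zero uniformly, also with respect to $\dot f$, because $|\Sigma\dot\fg|\le C(1+U)^{-1/2}$. By \eqref{interp} this proves \eqref{DG}.

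The operator $\cK_\ep$ does not depend on $L$. Fix $L$ small. By Proposition \ref{inv}, the map $f\mapsto f-(1+\cK_\ep)^{-1}G_\ep(f)$ is a contraction of a small ball about $f_*$. Its fixed point $f_\ep$ tends to $f_*$ in $\cY$.

Put $\eta=S_\ep(f_\ep,F)$. Then $\eta^B+\eta$ defines a classical solution of \eqref{NS}, which is smooth by elliptic regularity. Since $\fg^B+\fg\to0$ as $z\to\infty$, we have $\fu\to(1,0)$.

\smallskip
\textbf{Step 2.} The global bound.

Let $\zeta=\ep z$, and let $H$ be as in the appendix. In physical units,
\begin{equation}\label{phys}
u=\frac{U_B(\zeta)}{1+h^B+h},\qquad v=u\,(k^B+k)=\ep^2u\,\p_x(\eta^B+\eta).
\end{equation}
Since $U|\fg|\le C$, we get $\fu=(u_B(X,\zeta+H),0)+O(\ep)$. By Proposition \ref{S}(i), $\ep(y-F)=\zeta+H+O(\ep(1+\zeta))$. As $\p_{\tilde y}u_B$ decays exponentially, $\fu-\fu_B^\ep=O(\ep)$. Differentiating \eqref{phys} gives in the same way
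\begin{equation}\label{C1}
\ep^4|\nabla_{X,Y}(\fu-\fu_B^\ep)|\le C\|\Sigma\fg\|_\infty+o(1).
\end{equation}

\smallskip
\textbf{Step 3.} The three layers.

For bounded $x$, the functions $\eta^B$ and $\p_x\eta^B$ are $O(\ep^2)$, and $h^B=O(\ep^3)$. So \eqref{phys} and Proposition \ref{S}(ii) give the velocity limits in \eqref{I}. In the main layer, $\tilde y=\zeta-\ep A+o(\ep)$ and $h=o(\ep)$, which gives those in \eqref{II}. In the upper layer, $\bar y=\bar z+o(1)$, which gives the limit of $v$ in \eqref{III}.

We turn to the pressure. By \eqref{R},
\begin{equation}\label{press}
(-\p_{\bar z}\mathsf p,\p_x\mathsf p)=\fR^0\fg-f_\ep=O(\jx^{-\beta}).
\end{equation}
On the wall $\p_x\mathsf p\to P'$. For $\bar z>0$ we have, in distributions,
\[
\p_{\bar z}\mathsf p=-(\ep U)^2\p_x^2\eta+\mu\p_x\cD\fg+f_{\ep,1}\to e^{-\bar z|\p_x|}A''.
\]
Normalize $\mathsf p(0,0)=P(0)$. Then $\mathsf p\to e^{-\bar z|\p_x|}P$ locally uniformly in $\{\bar z\ge0\}$. This covers all three layers.

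It remains to treat $u$ in \eqref{III}. We must show that $U^2h\to e^{-\bar z|\p_x|}P$ for $\bar z\ge4\bar z_1$, where $\bar z_1>0$ is arbitrary. Split $f_\ep=f^{\rm in}+f^{\rm out}$ with $f^{\rm in}=\chi(\bar z/\bar z_1)f_\ep$. For $\bar z\ge\bar z_1$, the terms $\Sigma^B$, $\Theta^B$, $U''$ and $\mathbf r_\ep$ are $O(\ep^4)$. So \eqref{forms} gives there
\[
|f^{\rm out}|\le C\big(|\fg||\Theta\fg|+U^{-1}|\Sigma\fg|^2+\ep\jx^{-1}\big)\le C\ep\jx^{-\beta}.
\]
Only lengths $\rho\lesssim\ep^{-3}$ occur in \eqref{dyadic}. So $f^{\rm out}$ contributes $O(\ep^{1-3(1-\beta)})=o(1)$ to $U^2h$.

Now let $\eta^{\rm in}=S_\ep(f^{\rm in},F)$. At each frequency, $\Delta\eta^{\rm in}=U^{-1}(w-2U'\p_z\eta^{\rm in})$ is $O(e^{-c/\ep})$ for $\bar z\ge4\bar z_1$, by \eqref{decay}. Moreover
\[
(\p_z+|\alpha|)\eta^{\rm in}(z)=-\int_z^\infty e^{-|\alpha|(z'-z)}\Delta\eta^{\rm in}\,dz'.
\]
So the symbol of $U^2(\p_z+\ep^2|\p_x|)\eta^{\rm in}$, which has order $-1$, is $O(e^{-c/\ep}|\xi|^{-1})$. By interpolation its derivatives are exponentially small as well. Hence $U^2h=-|\p_x|\eta^{\rm in}+o(1)$, and Proposition \ref{S}(ii) completes the proof.
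\end{proof}

\section{Universality of the triple-deck structure}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) By Proposition \ref{S}(i), the map $f\mapsto-\fQ(\nabla S_0(f,F))$ is a contraction of a ball of radius $|F|_*$ in $\cY_{\frac35,\frac{19}{20}}$. Its fixed point gives an attached solution. If $h\in\cX$ solves the linearized equation, then Proposition \ref{S}(iii) gives $h=\p_zS_0(f,0)$ with $f=-\cK_0f$. Since $\|\cK_0f\|_{\frac13,\frac56}\le C\delta_0\|f\|_{\frac13,\frac56}$, the solution is nondegenerate.

Apply Section 4 with $(\gamma,\beta)=(\frac12,\frac9{10})$. By \eqref{press}, $p=O(\ep^{3\beta-1})$ for $Y<L$. Together with \eqref{C1}, this gives \eqref{H} if $\delta_0$ is small compared with $\delta_1$.

\smallskip
(b) Label the given family by the index $1$ and the family from (a) by the index $2$. We may decrease $L$. Below, $\theta$ denotes quantities that can be made arbitrarily small by choosing $\delta_0$, $\delta_1$, $L$, and then $\ep$, small. Put $Z=\ep^5z$, $\ell=L\ep^{-3}$ and
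\[
D_s=\{|X|\le sL,\ 0\le Z\le sL\},\qquad0<s\le1.
\]

\smallskip
\textbf{Step 1.} Streamline coordinates.

Let $\hat y=\ep(y-F)$. By \eqref{H} and the no-slip condition, $|\fu^i-\fu_B^\ep|\le\theta u_B$. So $u^i>0$ off the wall, and the wall shear is positive. Thus both flows have smooth displacements $\eta^i$ on $D_1$.

Integrating in $\hat y$, we see that $\zeta=\ep z=(1+O(\theta))\hat y$. Hence
\[
\fu^i=U_B(\zeta)\big(e_1+O(\theta)\big),\qquad\ep^4\nabla_{X,Y}\fu^i=U_B'(\zeta)\,e_1\otimes e_2+O(\theta).
\]
Since $\fu^i=U_B(\zeta)(1,k^i)/J^i$, this means that $|\Sigma\fg^i|\le\theta$.

Let a tilde now denote the difference of the two flows at the same point $(x,z)$. By the first part of \eqref{H}, the two streamlines with label $\zeta$ have heights $\hat y$ that differ by $o(1)(1+\zeta)$. Therefore
\begin{equation}\label{qs}
\mathfrak q:=\big(U_B(\zeta)^2\tilde\fg,\ \ep^5\tilde\eta,\ \ep^2\tilde{\mathsf p},\ \ep^4\Sigma\tilde\fg\big)\to0\quad\text{uniformly on }D_1.
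\end{equation}
Moreover $\tilde\eta=0$ on the wall, and
\begin{equation}\label{diff}
\fR^0\tilde\fg+\tilde\fN=(-\mu^{-1}\p_z,\p_x)\tilde{\mathsf p},\qquad\tilde\fN=\fQ(\fg^1)-\fQ(\fg^2)+U''\tilde ae_2.
\end{equation}

\smallskip
\textbf{Step 2.} The nonlinear term.

We use the admissible weight
\[
\varpi(r)=r^{-1/3}\big(r^{-1/6}+\min(r/\ell,\ell/r)^{1/6}\big).
\]
It satisfies $\sum_{\rho\ge1}\rho^{1/3}\varpi(\rho)\le C$, and $\ep\le CL^{1/3}\varpi$ on $D_1$. Let $N(s)$ be the value on $D_s$ of the norm
\begin{equation}\label{N}
\|\Theta\tilde\fg\|_{\frac12,\varpi}+\|\Sigma\tilde\fg\|_\infty+[\Sigma\tilde\fg]_{\frac56,r^{1/3}\varpi}.
\end{equation}
It is finite for each $\ep$, but no uniform bound is known yet. By construction, $\|\Theta\fg^2\|_{\frac12,\varpi}+\|\Sigma\fg^2\|_{\frac56,0}\le\theta$ on $D_1$. We claim that
\begin{equation}\label{Nest}
\|\tilde\fN\|_{\frac12,\varpi}\le\theta N(s)\quad\text{on }D_s.
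\end{equation}

The bound for $U''\tilde a$ follows from $\ep\le\theta\varpi$. The supremum bound for the other terms follows from
\begin{equation}\label{split}
\fQ(\fg^1)-\fQ(\fg^2)=\big[\cC(\Sigma\fg^1)-\cC(0)\big]\Theta\tilde\fg+\big[\cC(\Sigma\fg^1)-\cC(\Sigma\fg^2)\big]\Theta\fg^2.
\end{equation}
For the seminorm, consider the interval $\{|x'-x|\le\jx/2,\ |x'|\le s\ell\}$, of length $r\sim\jx$. Put $n=N(s)\jx^{1/3}\varpi(\jx)$. If $n\le1$, then $r^{1/2}[\Sigma\fg^1]_{1/2}\le\theta$ by interpolation, and \eqref{split} suffices. If $n\ge1$, apply Lemma \ref{tame} to both flows with $M=Cnr^{-5/6}$. It gives
\[
r^{1/2}[\fQ(\fg^i)]_{1/2}\le\theta nr^{-1/3}\le\theta N(s)\varpi(\jx).
\]
This proves \eqref{Nest}. The first bound in \eqref{tame1}, with $M=C(1+n)r^{-5/6}$, also gives
\begin{equation}\label{Nsub}
|\tilde\fN|\le C_L(1+N(s))^{2/3}\varpi(\jx)\quad\text{on }D_s\cap\{|x|\ge\ell/8\}.
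\end{equation}

Finally, $\ep^2\jx\varpi(\jx)\le C$ on $D_1$. So the first three entries of $\mathfrak q$ satisfy $\jx|\p_x\mathfrak q|\le C(1+N(s))$; for the pressure we use \eqref{diff} and \eqref{Nest}. The last entry is controlled by \eqref{N}. Interpolating with \eqref{qs}, we get
\begin{equation}\label{qest}
\|\mathfrak q\|_{\frac12,0}\le o(1)(1+N(s))^{2/3}\quad\text{on }D_s.
\end{equation}

\smallskip
\textbf{Step 3.} Localization.

Let $s<s'\le\min(2s,1)$. Let $\varphi=\varphi_1(X)\varphi_2(Z)$ be a standard cutoff, equal to $1$ on $D_s$ and supported in $D_{s'}$. By \eqref{diff},
\[
\nabla\cdot\big(\fR^0\nabla(\varphi\tilde\eta)-f\big)=0,\qquad
f=-\varphi\tilde\fN+\big[\fR^0\nabla,\varphi\big]\tilde\eta-\ep^3\tilde{\mathsf p}\,(-\p_Z\varphi,\p_X\varphi).
\]
We have $\p_x=\ep^3\p_X$ and $\nabla=\ep^5\nabla_{X,Z}$. So the last two terms of $f$ are sums of products of $\ep$, an entry of $\mathfrak q$, a bounded function of $z$, and an $(X,Z)$-derivative of $\varphi$ of order at most three. Hence
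\begin{equation}\label{fest}
\|f\|_{\frac12,\varpi}\le\theta N(s')+\frac{Cs}{s'-s}\sup_{D_{s'}\cap\{|x|\ge s\ell/4\}}\frac{|\tilde\fN|}\varpi+\frac{C_L}{(s'-s)^4}\|\mathfrak q\|_{\frac12,0},
\end{equation}
where the last norm is taken on $D_{s'}$.

Let $\hat N$ be the norm \eqref{N} of $\nabla(\varphi\tilde\eta)$ on the whole half-plane. By the uniqueness in Proposition \ref{ode}, the function $(1-\Pi)(\varphi\tilde\eta)$ is obtained from $f$ by the multipliers \eqref{orders}. By Lemma \ref{mult}, it contributes at most $C\|f\|_{\frac12,\varpi}$ to $\hat N$.

The function $\varphi\tilde\eta$ is supported in $|x|\le\ell$, while the kernel of $\Pi$ has width $\ell/(KL)$. So $\Pi(\varphi\tilde\eta)$ contributes at most $C(KL)^{1/2}\hat N$, which we absorb. We conclude that
\begin{equation}\label{Nf}
N(s)\le\hat N\le C\|f\|_{\frac12,\varpi}.
\end{equation}

\smallskip
\textbf{Step 4.} Two iterations.

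For $s\ge\frac12$, insert \eqref{Nsub} and \eqref{qest} in \eqref{fest}. Young's inequality gives
\[
N(s)\le\tfrac12N(s')+C_L(s'-s)^{-12}\qquad(\tfrac12\le s<s'\le1).
\]
Iterate along $s_j=1-\frac12\lambda_0^j$, where $\frac12<\lambda_0^{12}<1$. Since $N(1)<\infty$, we obtain $N(\frac12)\le C_L$, uniformly in $\ep$.

Now fix $s\le\frac14$ and take $s'=2s$. The last term in \eqref{fest} tends to zero by \eqref{qest}. The middle term is at most $\theta N(2s)$ by \eqref{Nest}. Hence
\[
\limsup_{\ep\to0}N(s)\le C\limsup_{\ep\to0}\|f\|_{\frac12,\varpi}\le\tfrac12\limsup_{\ep\to0}N(2s).
\]
So these upper limits tend to zero along $s=2^{-j}$.

For any $R$ and $s$, the set $\{|x|\le R,\ z\le R\ep^{-2}\}$ lies in $D_s$ when $\ep$ is small. Thus $\Sigma\tilde\fg\to0$ and $\Theta\tilde\fg\to0$ uniformly on it. By \eqref{diff}, $\p_x\tilde{\mathsf p}$ and $\p_{\bar z}\tilde{\mathsf p}$ tend to zero there.

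On the same set, \eqref{inth} and Lemma \ref{mult} give $|\p_x(1-\Pi)(\varphi\tilde\eta)|\le C_R\|f\|_{\frac12,\varpi}$. Also $|\p_x\Pi(\varphi\tilde\eta)|\le C\ep^3z\le CR\ep$. Hence $\p_x\tilde\eta\to0$. Finally $|\tilde\eta|\le o(1)z$. By the formula for the velocity in terms of $\eta^i$, the asserted limits pass from the second family to the first.
\end{proof}

\section{Global rigidity of attached solutions}

\begin{proof}[Proof of Theorem \ref{thm3}]
With $\mathsf s=1/J$, the vorticity is $\omega=\mathsf s^2+z\mathsf s\mathsf s_z$. In particular $\tau=\mathsf s(x,0)^2$. Equation \eqref{TDh} reads
\[
-z^2\mathsf s\mathsf s_x+\mathsf s\,\omega_z=P'.
\]
Multiplying by $h_*=(1-\mathsf s)/\mathsf s$ gives the pointwise identity
\[
\p_x\Big(\frac{z^2(1-\mathsf s)^2}2\Big)+\p_z\Big((1-\mathsf s)z\mathsf s\mathsf s_z-\frac{(1-\mathsf s)^2(1+2\mathsf s)}3\Big)+z\mathsf s\mathsf s_z^2=P'h_*.
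\]
Integrate over $\R\times[0,R]$. Every term is integrable, because $\beta>\frac56$ in \eqref{X}. The first term contributes nothing. The flux through $z=R$ is at most $C\int|\Sigma_*(x,R)|^2dx$, which tends to zero by dominated convergence.

Next, $|P'|\int_0^\infty|h_*|\,dz\le C\jx^{2/3-2\beta}$ is integrable. Letting $R\to\infty$, we find that the right side of \eqref{drag} equals $-\int P'(A+F)\,dx$.

By Proposition \ref{S}(ii) and (iii), $A'\in L^2$, and $P$ is its Hilbert transform. Both $A$ and $P$ tend to zero at infinity. Hence $\int P'A=-\int PA'=0$, which proves \eqref{drag}.

If $F=0$, then $\mathsf s_z=0$ and $\tau=1$. So $\mathsf s\equiv1$, that is, $(u_*,v_*)=(y,0)$.
\end{proof}

\appendix
\section{The Blasius flow in streamline coordinates}

Let $\Psi_B(X,\tilde y)=\int_0^{\tilde y}u_B$, and define $H$ by $\Psi_B(X,\zeta+H(X,\zeta))=\Psi_B(0,\zeta)$. Then
\[
u_B(X,\zeta+H)=\frac{U_B(\zeta)}{1+H_\zeta},\qquad H(0,\zeta)=H(X,0)=0.
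\]
We use two classical facts about $f_B$. First, $f_B''>0$. Second, $f_B(t)-t$ tends to a constant exponentially fast, together with all its derivatives.

The first fact shows that $\sqrt{f_B}$ is a smooth diffeomorphism of $[0,\infty)$. So $H$ is smooth up to $\zeta=0$. The second shows that, for $|X|\le X_0/2$, all derivatives of $H$ are bounded and those of $H_\zeta$ decay exponentially.

For $\ep\le L\le X_0/8$ put
\[
\eta^B(x,z)=\ep^{-1}\chi\Big(\frac X{2L}\Big)\chi(\ep^5z)\,H(X,\ep z),\qquad X=\ep^3x.
\]
Here $\p_x=\ep^3\p_X$, $\p_1=\ep^5\p_X$, $\p_z=\ep\p_\zeta$ and $U=U_B/\ep$. Since $\p_\zeta^jH=O(|X|)$, the first line of \eqref{blas} follows.

For $|X|\le2L$ we have $\fg^B=(0,H_\zeta)+O(\ep^4)$, together with all derivatives in $(X,\zeta)$. Therefore
\[
\fR(\fg^B)=\ep\Big(0,\ \p_{\tilde y}^2u_B-u_B\,\p_X\big[u_B(X,\zeta+H)\big]\Big)+O(\ep^5),
\]
and the error remains $O(\ep^5)$ after differentiation in $X$. The leading term vanishes, since it is the Prandtl equation written along streamlines. As $\jx\le C\ep^{-3}$ on the support of $\mathbf r_\ep$, this gives the second line of \eqref{blas}.

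\begin{thebibliography}{99}

\bibitem{DG} H. Dietert and D. G\'erard-Varet, \emph{On the ill-posedness of the triple deck model}, SIAM J. Math. Anal. 54 (2022); arXiv:2105.02053.

\bibitem{DWWZ} M. Dong, C. Wang, Q. Wu and Z. Zhang, \emph{On the classical solution for the steady triple-deck equations}, arXiv:2508.12965.

\bibitem{GZ} C. Gao and L. Zhang, \emph{On the steady Prandtl boundary layer expansions}, arXiv:2001.10700.

\bibitem{GM} D. G\'erard-Varet and Y. Maekawa, \emph{Sobolev stability of Prandtl expansions for the steady Navier--Stokes equations}, Arch. Ration. Mech. Anal. 233 (2019); arXiv:1805.02928.

\bibitem{GI} Y. Guo and S. Iyer, \emph{Validity of steady Prandtl layer expansions}, Comm. Pure Appl. Math. 76 (2023); arXiv:1805.05891.

\bibitem{IM} S. Iyer and Y. Maekawa, \emph{Local rigidity of the Couette flow for the stationary triple-deck equations}, arXiv:2405.10532.

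\bibitem{IMa} S. Iyer and N. Masmoudi, \emph{Global-in-$x$ stability of steady Prandtl expansions for 2D Navier--Stokes flows}, arXiv:2008.12347.

\bibitem{IV} S. Iyer and V. Vicol, \emph{Real analytic local well-posedness for the triple deck}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem{Me} A. F. Messiter, \emph{Boundary-layer flow near the trailing edge of a flat plate}, SIAM J. Appl. Math. 18 (1970).

\bibitem{Pl} L. Planti\'e, \emph{Le probl\`eme de la couche interne des mod\`eles asymptotiques de type triple couche: mod\`ele, analyse et simulations num\'eriques}, Ph.D. thesis, Universit\'e Paul Sabatier, Toulouse.

\bibitem{Sm} F. T. Smith, \emph{Laminar flow over a small hump on a flat plate}, J. Fluid Mech. 57 (1973).

\bibitem{St} K. Stewartson, \emph{On the flow near the trailing edge of a flat plate II}, Mathematika 16 (1969).

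\end{thebibliography}

\end{document}
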